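\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage{a4wide,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q_p}
\newcommand{\Pq}{\mathbb P_\omega}
\newcommand{\Eq}{\mathbb E_\omega}
\newcommand{\Pa}{\mathbf P}
\newcommand{\Ea}{\mathbf E}
\newcommand{\Ci}{\mathcal C_\infty}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\capa}{\mathrm{Cap}}
\newcommand{\Cov}{\mathrm{Cov}}
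\newcommand{\Var}{\mathrm{Var}}

\begin{document}

\title[Conductivity and giant clusters at criticality]{Conductivity and giant clusters at the critical level of strongly correlated percolation models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the level sets of the Gaussian free field and the vacant set of random interlacements at their critical levels, on $\Z^d$ and on supercritical Bernoulli clusters, in every dimension $d\geq3$. We prove that the effective conductivity vanishes at the critical level and is continuous there. On $\Z^d$ we also prove that large boxes contain a giant cluster with high probability if and only if the level lies strictly below the critical one. The main tool is a finite-size criterion for percolation which, despite the non-summable correlations, requires no sprinkling. We do not decide whether the percolation probability itself vanishes at the critical level.
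\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the behavior of strongly correlated percolation models \emph{at} their critical point. We treat the level sets of the Gaussian free field (GFF) and the vacant set of random interlacements. Both models have a non-trivial phase transition on $\Z^d$, $d\geq3$, see \cite{BLM,RS,SS,Sz10}, and the transition is sharp, see \cite{DGRS,DGRST}. Chiarini, Liu and Nitzschner \cite{CLN} recently showed that it remains non-trivial on the infinite cluster of supercritical Bernoulli percolation. These results leave open whether the transition is continuous.

For Bernoulli percolation this question now has an answer. Kozma and Nitzan \cite{KN} reduced the absence of a critical infinite cluster to a correlation inequality for product measures, and that inequality was proved in 2026, see \cite{Leder,OAI,Gou}. Continuity is also known for the GFF on the cable system, where exact formulas are available \cite{Lupu,DPR}. Neither method applies to the two discrete models, whose correlations decay like $|x|^{2-d}$. To our knowledge, it was not excluded that in three dimensions their critical configurations have all the usual macroscopic features of a supercritical one.

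We exclude this. We show that the transition is continuous when it is measured by the effective conductivity, and that on $\Z^d$ the critical level does not belong to the phase in which boxes contain a giant cluster. This falls short of the conjecture that there is no critical infinite cluster. Remark~\ref{rem:final} describes the remaining gap.

\medskip

Let us fix the set-up. Let $d\geq3$ and $p\in(p_c(d),1]$. We write $\Q$ for the law of Bernoulli bond percolation $\omega$ on $\Z^d$, and $\Ci$ for its infinite cluster. The value $p=1$ is allowed and gives the full lattice. Given $\omega$, the measure $\Pq$ governs one of two models on $\Ci$:
\begin{equation}\label{eq:models}
\begin{aligned}
&\text{the GFF $\varphi$:}&& \cO^t=\{x\in\Ci:\varphi_x\geq t\},&& t\in I=\R,\\
&\text{random interlacements $(\mathcal I^t)$:}&& \cO^t=\Ci\setminus\mathcal I^t,&& t\in I=(0,\infty).
\end{aligned}
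\end{equation}
We regard $\cO^t$ as an induced subgraph of $\Ci$ and call its vertices and edges \emph{open}. It decreases with $t$. We write $\Pa$ for the annealed law, and $\theta(t)$ for the $\Pa$-probability that $0$ lies in an infinite cluster of $\cO^t$. By the results quoted above, the critical level
\[
t_*=\sup\{t\in I:\theta(t)>0\}
\]
belongs to $I$. It is usually denoted by $h_*$ or $\alpha_*$ for the GFF, and by $u_*$ for interlacements.

Let $a_i^t$ be the indicator that $\{0,e_i\}$ is an edge of $\cO^t$. Let $\tau_x$ be the shift that moves $x$ to the origin, and put $D_if=f\circ\tau_{e_i}-f$. The \emph{effective conductivity} is
\begin{equation}\label{eq:sigma}
\sigma(t)=\inf_f\ \sum_{i=1}^d\Ea\big[a_i^t(\delta_{i1}+D_if)^2\big],
\end{equation}
where $f$ ranges over the bounded random variables. It is the homogenized conductance of the network $\cO^t$, and it determines the diffusivity of the random walk on $\cO^t$, see \cite{DFGW}. Finally, let $K_L^t$ be the number of vertices of the largest cluster of $\cO^t\cap B_L$, where $B_L=[-L,L]^d\cap\Z^d$.

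\begin{theorem}\label{thm:sigma}
Let $d\geq3$ and $p\in(p_c(d),1]$, and consider either model in \eqref{eq:models}. For $t\in I$ the following are equivalent:
\begin{enumerate}
\item[(i)] $\sigma(t)>0$;
\item[(ii)] $\theta(t)>0$, and $K_L^t/|B_L|\to\theta(t)$ in $\Pa$-probability as $L\to\infty$;
\item[(iii)] $\sigma(t')>0$ for some $t'>t$.
\end{enumerate}
There is a level $\bar t\in I$ with $\bar t\leq t_*$ such that these properties hold exactly when $t<\bar t$, and $\sigma$ is continuous at $\bar t$. In particular,
\begin{equation}\label{eq:main}
\lim_{t\to t_*}\sigma(t)=\sigma(t_*)=0 .
\end{equation}
If $p=1$, then $\bar t=t_*$.
\end{theorem}

Thus on $\Z^d$ the conductivity is an order parameter for both transitions, and it has no jump at $t_*$. The closest earlier statement we know is for Bernoulli percolation: Zhang \cite{Zhang} proved that the flow constant vanishes at $p_c$, building on the half-space theorem of \cite{BGN}. For $p<1$, the last remark of \cite{CLN} asks how a strongly supercritical regime should be defined on $\Ci$. The interval $\{t<\bar t\}$ is a candidate, and the theorem shows that it is non-empty and open.

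On the full lattice, property (ii) can be weakened considerably.

\begin{theorem}\label{thm:giant}
Let $d\geq3$ and $p=1$, and consider either model in \eqref{eq:models}. For every $\beta>0$,
\begin{equation}\label{eq:nogiant}
\limsup_{L\to\infty}\Pa\big[K_L^{t_*}\geq\beta|B_L|\big]<1 .
\end{equation}
Consequently, $t<t_*$ if and only if $\Pa[K_L^t\geq\beta|B_L|]\to1$ for some $\beta>0$ along some sequence of scales $L\to\infty$.
\end{theorem}

The sharpness theorems \cite{DGRS,DGRST} are used only to show that, for $p=1$, all levels below $t_*$ have these properties. The proofs of \eqref{eq:main} and \eqref{eq:nogiant} do not depend on them.

\medskip

Here is how the proofs go. For independent percolation, a sufficiently likely local gluing event forces percolation, and it remains likely when the parameter is moved a little. For our models this reasoning breaks down. Renormalization requires a sprinkling of the level, see \cite{Sz12,PT,PR}, so it yields percolation at a level which is \emph{lower} than the initial one. This is useless at $t_*$.

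Our starting point is that two effects have exactly the same order. Moving the level by $ML^{-(d-2)/2}$ changes the law in a box of side $L$ by a density whose second moment is bounded uniformly in $L$. So this much sprinkling is free, in either direction. The same amount also suffices to decouple two such boxes, with an error of order $M^{-2}$. There is no room for a logarithmic loss, and in Section~\ref{sec:estimates} we prove estimates which have none. They use only upper bounds on the Green function, so they hold on $\Ci$ too. The outcome is Theorem~\ref{thm:criterion}, a finite-size criterion at level $t$ which implies $\sigma(t')>0$ for some $t'>t$.

We then have to verify the criterion without changing the level. If $\sigma(t)>0$, there are stationary divergence-free currents in all $d$ directions. They stay divergence-free when they are restricted to any union of clusters of a box. After local averaging, this says that the gradient of the indicator of such a union is the divergence of a small field. By an inequality of Ne\v{c}as, the indicator is then almost constant, so one cluster dominates. For Theorem~\ref{thm:giant} we use positive association twice. We first grow a giant cluster into one that is dense in every part of a much larger box, and then show that this cluster absorbs all other giants.

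Section~\ref{sec:notation} contains notation and preliminary facts. Sections~\ref{sec:estimates} and \ref{sec:criterion} establish the criterion. Theorem~\ref{thm:sigma} is proved in Section~\ref{sec:sigma}, except for its last sentence. That sentence and Theorem~\ref{thm:giant} are proved in Section~\ref{sec:giant}.

The letters $c,C$ stand for positive constants that may change at each occurrence. Unless we say otherwise, they depend only on $d$ and $p$. ``With high probability'' means with probability tending to one.

\section{Notation and useful results}\label{sec:notation}

We write $|\cdot|$ for the supremum norm on $\Z^d$, and $B(x,r)$ for the corresponding closed ball. A \emph{cluster of $B$} is a connected component of $\cO^t\cap B$, at the level $t$ under discussion. Events are called increasing or decreasing according to their dependence on the open subgraph.

\subsection{Random walk and regularity of the environment}

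Let $\omega_x$ be the degree of $x$ in $\Ci$. Let $P_x$ be the law of the discrete-time simple random walk $X$ on $\Ci$, and put $P_e=\sum_xe(x)P_x$ for a measure $e$. The Green function is $g(x,y)=\omega_y^{-1}\sum_nP_x[X_n=y]$. We denote entrance times, return times and exit times by $H_K$, $\widetilde H_K$ and $T_U$. For finite sets $K\subseteq U$ with $K\subseteq\Ci$, and $y\in K$, put
\[
e_K(y)=\omega_yP_y[\widetilde H_K=\infty],\qquad e_{K,U}(y)=\omega_yP_y[T_U<\widetilde H_K],\qquad \capa(K)=\sum_ye_K(y).
\]
We have $P_x[H_K<\infty]=\sum_yg(x,y)e_K(y)$. Deleting edges decreases capacities, so
\begin{equation}\label{eq:cap}
\capa(K)\leq Cr^{d-2}\qquad\text{if }K\subseteq B(z,r)\cap\Ci,\ r\geq1 .
\end{equation}

The GFF is the centered Gaussian field with covariance $g$. The sets $\mathcal I^t\cap K$, $t>0$, are obtained from a Poisson process of labelled walks with intensity $ds\otimes P_{e_K}$, by taking the traces on $K$ of the walks with label $s\leq t$, see \cite{Sz10,Te09}. We realize $\Pa$ as the law of $(\omega,\Phi)$. Here $\Phi_x$ is $\varphi_x$ in the first model and the smallest label visiting $x$ in the second, and $\Phi_x=-\infty$ off $\Ci$. This law is invariant under all symmetries of $\Z^d$. Since $\Pa[\Phi_0=t]=0$, for each $t\in I$ we have $\cO^t=\{\Phi\geq t\}$ almost surely.

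\begin{lemma}\label{lem:R}
There are random variables $R_x=R_0\circ\tau_x\geq1$, depending on $\omega$ only, with the following properties.
\begin{enumerate}
\item[(a)] $\Q[R_0>r]\leq Ce^{-r^c}$.
\item[(b)] If $x,y\in\Ci$ and $|x-y|\geq R_x$, then $g(x,y)\leq C|x-y|^{2-d}$. If $x\notin\Ci$, then the $\omega$-cluster of $x$ is contained in $B(x,R_x)$.
\item[(c)] For each $r\geq1$, on the event $\{R_x\leq r\}$ the variable $R_x$ agrees with a function of the edges in $B(x,3r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $p=1$ take $R_x=1$. For $p<1$ we use results of \cite{Ba,BH}, in the form recorded in \cite[Lemmas 2.1 and 2.2]{CLN}. To each cube one attaches an event, determined by the edges of the concentric cube of three times the size. Let $S_x$ be the largest side length of a cube containing $x$ whose event fails. Then $S_x$ has a stretched exponential tail, and the bound on $g$ holds when $|x-y|\geq C_0S_x$, for some $C_0\geq1$. Let $R_x$ be the maximum of $1$, $C_0S_x$, and the radius about $x$ of the $\omega$-cluster of $x$ if this cluster is finite. That radius has an exponential tail \cite[Chapter 8]{Gr}, and (a)--(c) follow.
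\end{proof}

We call a set \emph{$r$-regular} if $R_x\leq r$ at each of its points.

\begin{lemma}\label{lem:hit}
There is an integer $D\geq20$ with the following property. Let $r\geq1$, let $K\subseteq B(z,r)\cap\Ci$ be $r$-regular, and let $x\in\Ci$. If $|x-z|\geq Dr/4$, then $P_x[H_K<\infty]\leq\frac12$. If $|x-z|\geq Dr/2$ and $R_x\leq r$, then
\begin{equation}\label{eq:hit}
P_x[H_K<\infty,\,X_{H_K}=y]\leq C|x-z|^{2-d}e_K(y)\qquad\text{for all }y\in K .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:cap} and Lemma~\ref{lem:R}(b), $P_x[H_K<\infty]\leq C(r/|x-z|)^{d-2}$. This gives the first claim. For the second, let $U=B(z,|x-z|/2)$. By reversibility, the left side of \eqref{eq:hit} equals $\omega_y/\omega_x$ times the expected number of visits to $x$ before $\widetilde H_K$ under $P_y$. By the Markov property at $T_U$, it is at most $e_{K,U}(y)\max_vg(v,x)$, where $v$ runs over the possible exit points of $U$. The maximum is at most $C|x-z|^{2-d}$, because $R_x\leq r$. Finally, $e_{K,U}\leq2e_K$ by the first claim.
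\end{proof}

\subsection{Ergodicity and uniqueness of the infinite cluster}

For $p=1$ the next lemma is known. The rerouting of trajectories in its proof adapts an idea of Teixeira \cite{TeU}.

\begin{lemma}\label{lem:unique}
The measure $\Pa$ is ergodic. For each $t\in I$, almost surely $\cO^t$ has at most one infinite cluster.
\end{lemma}

\begin{proof}
Fix finite sets $K,K'$. For almost every $\omega$, the maximum of $g$ between $K$ and $x+K'$ tends to $0$ as $|x|\to\infty$. The two capacities stay bounded. So the maximal correlation between the restrictions of $\varphi$ to the two sets tends to $0$, see \cite[Section 2.2]{CLN}. Likewise, the expected number of trajectories with label at most $t$ that visit both sets tends to $0$. In both models the two restrictions of $\Phi$ are therefore asymptotically independent under $\Pq$. As $\Q$ is mixing, so is $\Pa$. In particular, the number $N$ of infinite clusters is almost surely constant.

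Suppose that $1\leq N<\infty$. Given $\omega$, choose a finite connected set $W\subseteq\Ci$ which meets all infinite clusters with positive probability. Make $W$ open, either by raising $\varphi$ on $W$ or by deleting the trajectories that visit $W$. The new configuration has a law which is absolutely continuous with respect to $\Pq$. Hence with positive probability, and so almost surely, some infinite cluster has density $\theta(t)$. The union of the other infinite clusters is a stationary random set of density zero, so it is empty. Thus $N=1$.

Suppose that $N=\infty$. By the counting argument of Burton and Keane \cite{BK}, we reach a contradiction if, with positive probability, there is a finite connected open set $T$ whose removal splits its cluster into at least three infinite parts. For the GFF this follows by the usual local modification, since the values on a finite subset of $\Ci$ have a positive conditional density.

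For interlacements, let $\Lambda$ be the $\ell^1$-ball of radius $n$, and let $S_k$ be the $\ell^1$-sphere of radius $k$. For large $n$, with positive probability, some trajectory with label at most $t$ visits $\Lambda$, and there are $a_1,a_2,a_3\in S_n$ as follows. They are at mutual distance at least $10$ and lie in different clusters, and each is the only vertex in $\Lambda$ of an infinite open path. Obtain $a_i'\in S_{n-1}$ from $a_i$ by moving a coordinate of largest modulus one step towards $0$. Put
\[
\Sigma=(S_n\cup S_{n-1})\setminus\{a_i,a_i':i\leq3\},\qquad T=\Lambda\setminus\Sigma .
\]
The set $T$ is connected in $\Z^d$, and so is $\Sigma$. Indeed, near $a_i$ the connected shell $S_n\cup S_{n-1}$ consists of two-point columns parallel to $\{a_i,a_i'\}$. Contracting these columns gives a piece of $\Z^{d-1}$. As $d-1\geq2$, a path can go around the one deleted column.

Now set $\omega=1$ on all edges inside $\Lambda$. Replace each maximal stretch in $\Lambda$ of a trajectory with label at most $t$ by a path in $\Sigma$ with the same endpoints, and let one of these paths cover $\Sigma$. This is possible because the endpoints lie in $S_n\setminus\{a_1,a_2,a_3\}$. In the new configuration, $T$ has the required property.

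It remains to check absolute continuity. Let $\Lambda'=\Lambda\cup S_{n+1}$. The edges inside $\Lambda$ affect neither the law of the trajectories avoiding $\Lambda'$, nor the equilibrium measure of $\Lambda'\cap\Ci$. Given its first and last points in $\Lambda'$, they do not affect the law of the two infinite ends of a trajectory. The remaining data consist of finitely many edge states and finitely many finite paths. Each admissible value of these data has positive probability. So the modified configurations have positive probability.
\end{proof}

\section{Quenched estimates at the scale of the fluctuations}\label{sec:estimates}

This section contains all the information on the two models that the renormalization needs. To state it in a common form, put $w(t)=1$ for the GFF and $w(t)=t$ for interlacements.

The first estimate says that a shift of order $r^{-(d-2)/2}$ is free at scale $r$. Changes of measure of this kind are used to bound critical exponents in \cite{DM}.

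\begin{lemma}\label{lem:shift}
Let $A$ be an event depending on $B(z,r)$, where $r\geq1$, and let $t,t+s\in I$. Then
\[
\big|\Pq[\cO^{t+s}\in A]-\Pq[\cO^t\in A]\big|\leq\big(e^{Cs^2r^{d-2}/w(t)}-1\big)^{1/2}\,\Pq[\cO^t\in A]^{1/2}.
\]
The same bound holds for $\Pa$.
\end{lemma}

\begin{proof}
Let $K=B(z,r)\cap\Ci$. On $K$, passing from $t$ to $t+s$ amounts to subtracting the function $sP_\cdot[H_K<\infty]$ from $\varphi$, or to changing the mean of a Poisson variable from $t\,\capa(K)$ to $(t+s)\capa(K)$. In both cases the density has second moment $\exp(s^2\capa(K)/w(t))$. Apply the Cauchy--Schwarz inequality and \eqref{eq:cap}. The annealed bound follows by Jensen's inequality.
\end{proof}

The second estimate is a decoupling inequality with no volume factor. Its Gaussian case is due to Muirhead \cite{Mu}.

\begin{lemma}\label{lem:dec}
Let $r\geq1$ and $\Delta=|z_1-z_2|\geq Dr$. For $i=1,2$, let $K_i\subseteq B(z_i,r)\cap\Ci$ be $r$-regular, and let $A_i$ be a monotone event which, for the given $\omega$, depends only on the states of the vertices of $K_i$. For $t\in I$ and $\varepsilon>0$, put $f_i=\varepsilon^{-1}\int_t^{t+\varepsilon}\one\{\cO^s\in A_i\}\,ds$. Then
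\[
|\Cov_\omega(f_1,f_2)|\leq C\,w(t+\varepsilon)\,\varepsilon^{-2}\Delta^{2-d}.
\]
\end{lemma}

\begin{proof}
For the GFF, $f_i$ is monotone in $\varphi$, and adding a constant $b$ to $\varphi$ changes it by at most $|b|/\varepsilon$. So $f_i$ is $\varepsilon^{-1}$-Lipschitz for the supremum norm, and $\sum_x|\partial_xf_i|\leq1/\varepsilon$ almost everywhere. If $\varphi'$ is an independent copy of $\varphi$, the Gaussian covariance formula reads
\[
\Cov_\omega(f_1,f_2)=\int_0^1\sum_{x\in K_1,\,y\in K_2}g(x,y)\,\Eq\big[\partial_xf_1(\varphi)\,\partial_yf_2(s\varphi+\sqrt{1-s^2}\varphi')\big]ds .
\]
The claim follows from Lemma~\ref{lem:R}(b).

For interlacements, let $K=K_1\cup K_2$. The process $J_v=\mathcal I^v\cap K$, $v\geq0$, is a finite Markov chain started from $\varnothing$. Its generator is
\[
\mathcal LF(J)=\int D_XF(J)\,dP_{e_K},\qquad D_XF(J)=F\big(J\cup(X[0,\infty)\cap K)\big)-F(J).
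\]
View $\one_{A_i}$ as a function of the occupied set, and for $v\leq t+\varepsilon$ put
\[
F_v^i=\frac1\varepsilon\int_{t\vee v}^{t+\varepsilon}e^{(s-v)\mathcal L}\one_{A_i}\,ds .
\]
The martingale $\Eq[f_i\,|\,J_s,\,s\leq v]$ differs from $F^i_v(J_v)$ by a continuous process. Computing the bracket of the two martingales gives
\begin{equation}\label{eq:bracket}
\Cov_\omega(f_1,f_2)=\Eq\int_0^{t+\varepsilon}\!\!\int D_XF^1_v(J_v)\,D_XF_v^2(J_v)\,dP_{e_K}\,dv .
\end{equation}
The function $F_v^i$ is monotone and depends only on $J\cap K_i$. Moreover, $\varepsilon\mathcal LF_v^i$ is a difference of two probabilities. Hence, for \emph{every} set $J$,
\begin{equation}\label{eq:uniform}
\int|D_XF_v^i(J)|\,dP_{e_{K_i}}=\int|D_XF_v^i(J)|\,dP_{e_K}=|\mathcal LF_v^i(J)|\leq1/\varepsilon .
\end{equation}

Fix $v$ and $J$. Let $b_i(n)=|F_v^i(J\cup(X[0,n]\cap K))-F_v^i(J)|$, with $b_i(-1)=0$. This sequence is non-decreasing, and it increases only when $X_n\in K_i$. As $K_1$ and $K_2$ are disjoint,
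\[
b_1(\infty)b_2(\infty)=\sum_{i=1}^2\sum_{n\geq0}\big(b_i(n)-b_i(n-1)\big)\big(b_{3-i}(\infty)-b_{3-i}(n)\big).
\]
On $\{X_n\in K_i\}$, the last factor has conditional mean at most $C\Delta^{2-d}/\varepsilon$ given $X[0,n]$. This follows from \eqref{eq:hit} for $K_{3-i}$, together with \eqref{eq:uniform} for the set $J\cup(X[0,n]\cap K)$. Summing over $n$ and using \eqref{eq:uniform} again, we bound the inner integral in \eqref{eq:bracket} by $C\Delta^{2-d}\varepsilon^{-2}$ in absolute value.
\end{proof}

The third estimate says that the law in a box hardly depends on the distant environment. For interlacements on $\Z^d$, a related comparison with independent excursions is proved by another method in \cite{dBGP}.

\begin{lemma}\label{lem:local}
Let $r\geq1$ and $R\geq Dr$ be integers. Suppose that $\omega$ and $\omega'$ agree in $B(z,R+1)$, and that this box is $r$-regular for both. Then for each $t\in I$, the laws of $\cO^t\cap B(z,r)$ under $\Pq$ and $\mathbb P_{\omega'}$ are at total variation distance at most $C(r/R)^{1/2}$.
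\end{lemma}

\begin{proof}
By Lemma~\ref{lem:R}(b), the set $K=B(z,r)\cap\Ci$ is the same in both environments. Let $U=B(z,R)$. We compare $\Pq$ with a law that depends only on $K$ and on the edges meeting $U$.

\emph{The GFF.} Write $\varphi=\psi+\xi$. Here $\psi$ is the free field with zero boundary values outside $U$, and $\xi$ is independent of $\psi$ and harmonic in $U\cap\Ci$. For $x\in B(z,2r)\cap\Ci$ we have $\Eq[\xi_x^2]=E_x[g(X_{T_U},x)]\leq CR^{2-d}$. Let $\chi$ be a $(1/r)$-Lipschitz function which equals $1$ on $B(z,r)$ and vanishes when $|x-z|\geq2r$. Since $\xi$ is harmonic, the Dirichlet energy of $\chi\xi$ is
\[
\mathcal E(\chi\xi)=\sum_{\{x,y\}\text{ edge of }\Ci}(\chi_x-\chi_y)^2\xi_x\xi_y .
\]
Its mean is at most $C(r/R)^{d-2}$. By the Cameron--Martin formula, given $\xi$, the laws of $\psi$ and $\psi+\chi\xi$ are at distance at most $\mathcal E(\chi\xi)^{1/2}$. As $\psi+\chi\xi=\varphi$ on $K$, the claim follows.

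\emph{Interlacements.} A walk under $P_{e_K}$ performs successive excursions $\zeta_1,\dots,\zeta_N$. Each starts in $K$ and ends when it leaves $U$. Let $\mu$ be the image of $P_{e_{K,U}}$ under stopping at $T_U$. Let $m\leq2\capa(K)$ be its mass, and put $\kappa=CR^{2-d}$. We use three facts.
\begin{enumerate}
\item[(a)] $\sum_jP_{e_K}[j\leq N,\,\zeta_j\in\cdot\,]=\mu$. Indeed, reverse the path before a visit to $y\in K$. The visit starts an excursion precisely when the reversed path has no other point in $K$ or leaves $U$ before returning to $K$. By reversibility and the last-exit decomposition, the total mass of such visits is $e_{K,U}(y)$.
\item[(b)] The distribution of $\zeta_1$ lies between $\mu/2$ and $\mu$.
\item[(c)] Given $\zeta_1,\dots,\zeta_j$, there is a further excursion with probability at most $\frac12$, and its distribution is bounded by $\kappa\mu$.
\end{enumerate}
Facts (b) and (c) come from Lemma~\ref{lem:hit}.

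For $s\in[0,t]$, let $\Xi_s$ be the point process of the excursions of the interlacement at level $s$, superposed with an independent Poisson process of intensity $(t-s)\mu$. The law of $\Xi_0$ is local in the required sense. Let $f$ be a function of a point measure with values in $[0,1]$, and write $D_\zeta f(\Xi)=f(\Xi+\delta_\zeta)-f(\Xi)$. Differentiating the Poisson intensities, using (a), and telescoping twice, we get
\begin{equation}\label{eq:lindeberg}
\begin{aligned}
\frac d{ds}\mathbb E f(\Xi_s)&=\int\mathbb E\Big[f\Big(\Xi_s+\sum_{j\leq N}\delta_{\zeta_j}\Big)-f(\Xi_s)-\sum_{j\leq N}D_{\zeta_j}f(\Xi_s)\Big]dP_{e_K}\\
&=\int\sum_{i<j\leq N}\mathbb E\Big[D_{\zeta_i}D_{\zeta_j}f\Big(\Xi_s+\sum_{l<i}\delta_{\zeta_l}\Big)\Big]dP_{e_K}.
\end{aligned}
\end{equation}
By (b) and (c), the walks with $N=1$ have intensity at least $\mu/4$. So $\Xi_s$ is the sum of a Poisson process of intensity $t\mu/4$ and an independent process. For a Poisson process $\Pi$ of intensity $\lambda$ and $|F|\leq1$, the Fock space isometry \cite[Chapter 18]{LP} gives $\iint(\mathbb E D_\zeta D_{\zeta'}F(\Pi))^2d\lambda\,d\lambda\leq2$. By Cauchy--Schwarz, for any fixed point measure $\eta$,
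\[
\iint\big|\mathbb E D_\zeta D_{\zeta'}f(\Xi_s+\eta)\big|\,\mu(d\zeta)\,\mu(d\zeta')\leq6m/t .
\]

By (c), given $\zeta_1,\dots,\zeta_i$, the distributions of the $\zeta_j$ with $j>i$ add up to at most $2\kappa\mu$. So the terms with $i=1$ in \eqref{eq:lindeberg} contribute at most $12\kappa m/t$ in absolute value. For $i\geq2$, the histories $(\zeta_1,\dots,\zeta_{i-1})$ have mass at most $2^{2-i}m$, and $\zeta_i$ has conditional distribution at most $\kappa\mu$. These terms contribute at most $24(\kappa m)^2/t$ in total. We integrate over $s\in[0,t]$ and conclude with $\kappa m\leq C(r/R)^{d-2}$.
\end{proof}

For Section~\ref{sec:giant} we record a law of large numbers which is uniform over scales.

\begin{corollary}\label{cor:lln}
Let $p=1$ and $t\in I$. There is a function $\gamma$ with $\gamma(K)\to0$ as $K\to\infty$ such that the following holds. If $A$ is an increasing event for $\cO^t$ depending on $B_r$, $r\geq1$, and $Q$ is a cube of side at least $Kr$, then
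\[
\Var\Big(\frac1{|Q|}\sum_{x\in Q}\one_A\circ\tau_x\Big)\leq\gamma(K).
\]
\end{corollary}

\begin{proof}
Let $\Delta=|x|$, with $\Delta/r$ large, and let $\varepsilon=(r^2\Delta)^{-(d-2)/6}$. Apply Lemma~\ref{lem:dec} on the interval $[t-\varepsilon,t]$. It bounds the probability that both $A$ and its translate by $x$ occur at level $t$ by $\Pa[\cO^{t-\varepsilon}\in A]^2+Cw(t)\varepsilon^{-2}\Delta^{2-d}$. By Lemma~\ref{lem:shift}, the covariance of the two events is then at most $C(t)(r/\Delta)^{1/6}$. Sum over pairs of points of $Q$.
\end{proof}

\section{A finite-size criterion without sprinkling}\label{sec:criterion}

\begin{definition}\label{def:test}
A \emph{test at scale $L\in\mathbb N$} consists of a number $m>0$ and an increasing event depending on $B_L$. A vertex $y$ is \emph{marked} if the translate of this event to $y$ occurs. For $x\in L\Z^d$, let $Q_x=x+[0,L)^d$ and
\begin{align*}
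A_x&=\left\{\begin{array}{l}\text{some cluster of $B(x,4L)$ has more than $m$ marked vertices}\\ \text{in each $Q_y$ with $y\in L\Z^d$, $|y-x|\leq L$}\end{array}\right\},\\
A'_x&=\{Q_x\text{ contains at most $2m$ marked vertices}\}.
\end{align*}
\end{definition}

The event $A_x$ is increasing, $A_x'$ is decreasing, and both depend on $B(x,4L)$. By the pigeonhole principle, for neighbors $x,x'$ in $L\Z^d$,
\begin{equation}\label{eq:glue}
\text{on $A_x\cap A_{x'}\cap A'_x$, any two clusters realizing $A_x$ and $A_{x'}$ intersect.}
\end{equation}

\begin{theorem}\label{thm:criterion}
There is $\delta=\delta(d,p)>0$ such that the following holds for each $t\in I$ and all $L\geq L_*(t)$, where $L_*$ is locally bounded on $I$. If some test at scale $L$ satisfies
\begin{equation}\label{eq:criterion}
\Pa[\cO^t\in A_0\cap A_0']\geq1-\delta,
\end{equation}
then $\sigma\big(t+w(t)^{1/2}L^{-(d-2)/2}\big)>0$.
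\end{theorem}

We first prove a version with an explicit amount of sprinkling. The cascading events in its proof follow \cite{Sz12,DRS}. The exclusion of bad parts of the environment at the lowest scale follows \cite{CLN}. Bounding the conductivity by means of disjoint crossings is classical, see \cite{CC}.

\begin{proposition}\label{prop:renorm}
There are $M\geq1$, $\delta_0>0$ and $L_{\min}$, depending only on $d$ and $p$, such that the following holds. Consider a test at scale $L\geq L_{\min}$. Let $\varepsilon>0$ and $t-2\varepsilon\in I$, and assume that
\begin{gather}
\varepsilon^2\geq M\,w(t+2\varepsilon)\,L^{2-d},\label{eq:eps}\\
\Pa[\cO^{t+2\varepsilon}\notin A_0]+\Pa[\cO^{t-2\varepsilon}\notin A_0']\leq\delta_0 .\label{eq:seed}
\end{gather}
Then $\sigma(t)>0$.
\end{proposition}

\begin{proof}
\emph{Step 1: scales.} Put $D'=7D$ and $\ell_k=12(D'+1)(k+1)^2$. Let
\[
L_0=L,\qquad L_{k+1}=\ell_kL_k,\qquad \F_k=L_k(\Z^2\times\{0\}^{d-2}).
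\]
For $Z\subseteq\F_0$, put $Z_0=Z$. Let $Z_{k+1}$ be the set of $x\in\F_{k+1}$ for which $Z_k\cap B(x,2L_{k+1})$ contains two points at distance at least $D'L_k$. The property $x\in Z_k$ is increasing in $Z$, and it depends only on $Z\cap B(x,3L_k)$. There are at most $(5\ell_k)^4$ pairs of points to consider. Fix $a\in(0,1)$ so small that
\begin{equation}\label{eq:a}
(5\ell_k)^4\cdot6a^24^{-k}\leq a2^{-k-1}\qquad\text{for all }k\geq0 .
\end{equation}

\emph{Step 2: the environment.} For $x\in\F_0$ let
\[
h_x(\omega)=\Pq[\cO^{t+2\varepsilon}\notin A_x]+\Pq[\cO^{t-2\varepsilon}\notin A_x'].
\]
Let $G_x$ be the event that $B(x,KL+1)$ is $L$-regular, and let $\mathcal F_x$ be generated by the edges of this box. By Lemma~\ref{lem:local} we can fix the integer $K=K(d,p)$ so that the values of $h_x$ at two environments in $G_x$ which agree in the box differ by at most $a/4$. Put
\[
\bar h_x=\frac{\mathbb E_{\Q}[h_x\one_{G_x}\,|\,\mathcal F_x]}{\Q[G_x\,|\,\mathcal F_x]},
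\]
with $0/0=0$. Then $|h_x-\bar h_x|\leq a/4$ almost surely on $G_x$. Define
\[
Z^0=\{x\in\F_0:G_x\text{ fails or }\bar h_x>a/2\}.
\]
Off $Z^0$ we have $h_x\leq a$. By \eqref{eq:seed}, $\Q[x\in Z^0]\leq\Q[G_x^c]+4\delta_0/a$.

Let $q_k=\Q[0\in Z_k^0]$, and fix $k_0$ with $L_{k_0}\geq(K+1)L$. A union bound gives $q_{k_0}\leq a2^{-k_0}$ if $\delta_0$ is small and $L_{\min}$ is large. Now let $k\geq k_0$. By Lemma~\ref{lem:R}(c), when $B(y,4L_k)$ is $L_k$-regular, the event $\{y\in Z^0_k\}$ agrees with an event depending on the edges of $B(y,7L_k)$. By Lemma~\ref{lem:R}(a), this regularity fails with probability at most $a^24^{-k}$ if $L_{\min}$ is large. Suppose that $q_k\leq a2^{-k}$ and $|y-y'|\geq D'L_k$. By independence,
\[
\Q[y,y'\in Z_k^0]\leq(q_k+a^24^{-k})^2+2a^24^{-k}\leq6a^24^{-k}.
\]
With \eqref{eq:a}, induction yields
\begin{equation}\label{eq:q}
q_k\leq a2^{-k}\qquad\text{for all }k\geq k_0 .
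\end{equation}

\emph{Step 3: the field.} Fix $\omega$. Define
\[
Z^+(s)=\{x\in\F_0\setminus Z^0:\cO^s\notin A_x\},\qquad Z^-(s)=\{x\in\F_0\setminus Z^0:\cO^s\notin A'_x\},
\]
and $t_k^\pm=t\pm2^{1-k}\varepsilon$. The set $Z^+(s)$ increases with $s$, while $Z^-(s)$ decreases. We claim that
\begin{equation}\label{eq:p}
\Pq[x\in Z_k^\pm(t_k^\pm)]\leq a2^{-k}\qquad\text{for all }k\geq0,\ x\in\F_k .
\end{equation}
For $k=0$ this holds because $h_x\leq a$ off $Z^0$. Assume it for $k$, and let $y,y'\in\F_k$ with $|y-y'|\geq D'L_k$. The event $\{y\in Z_k^\pm(s)\}$ is monotone in $\cO^s$, and it depends on an $L$-regular subset of $B(y,7L_k)$. The average of its indicator over $s$ between $t_k^\pm$ and $t^\pm_{k+1}$ is at least the indicator at $t^\pm_{k+1}$, and at most the indicator at $t_k^\pm$. Lemma~\ref{lem:dec} and \eqref{eq:eps} give
\[
\Pq[y,y'\in Z_k^\pm(t^\pm_{k+1})]\leq a^24^{-k}+\frac CM\,4^k\Big(\frac L{L_k}\Big)^{d-2}\leq2a^24^{-k},
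\]
once $M$ is large, because $L_k\geq16^kL$. By \eqref{eq:a}, this proves \eqref{eq:p} for $k+1$.

\emph{Step 4: counting good vertices.} Call $x\in\F_k$ \emph{$k$-good} if it lies in none of $Z_k^0$, $Z_k^+(t)$, $Z_k^-(t)$. By \eqref{eq:q}, \eqref{eq:p} and monotonicity, this has $\Pa$-probability at least $1-3\cdot2^{-k}$ for $k\geq k_0$. If $x$ is $0$-good, then $\cO^t\in A_x\cap A_x'$.

For $x\in\F_0$, let $\pi_k(x)$ be a nearest point of $\F_k$. A $*$-path is a path in $\F_0$ whose steps have norm $L$. Put $n_0=1$ and $n_{k+1}=(\ell_k-3(D'+1))n_k$. Our choice of $\ell_k$ ensures that $n_k\geq L_k/(2L)$. We claim that
\begin{equation}\label{eq:count}
\begin{minipage}{0.8\textwidth}
if $\pi_k(x)$ is $k$-good, then every $*$-path from $x$ which reaches distance $L_k$ from $x$ visits at least $n_k$ distinct $0$-good vertices before it first does so.
\end{minipage}
\end{equation}
This is clear for $k=0$. For the step from $k$ to $k+1$, let $0\leq j<\ell_k$. Let $y_j$ be the last vertex of the path at distance $jL_k$ from $x$ before the path first reaches distance $(j+1)L_k$. The points $\pi_k(y_j)$ lie in $B(\pi_{k+1}(x),2L_{k+1})$. In this box each of the three bad sets of index $k$ has diameter less than $D'L_k$. So $\pi_k(y_j)$ is $k$-good for all but at most $3(D'+1)$ values of $j$. For each such $j$, the induction hypothesis provides $n_k$ vertices which are $0$-good, at distances in $[jL_k,(j+1)L_k)$ from $x$. This proves \eqref{eq:count}.

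\emph{Step 5: conclusion.} For large $k$, with probability at least $\frac12$ both $0$ and $L_ke_1$ are $k$-good. On this event, every bottom-to-top $*$-crossing of the square $\F_0\cap[0,L_k]^d$ contains at least $L_k/(2L)$ vertices which are $0$-good. By planar duality and Menger's theorem, the square has at least $L_k/(2L)$ disjoint nearest-neighbor left-to-right crossings made of $0$-good vertices.

By \eqref{eq:glue}, within distance $4L$ of each crossing there is a simple open path along which the first coordinate increases by at least $L_k-8L$. Each edge belongs to at most $C$ of these paths. All of them lie in a fixed slab with at most $CL_k^2L^{d-2}$ edges. Let $f$ be bounded, and sum the absolute increments of $x\mapsto x_1+f\circ\tau_x$ over the open edges of the slab. Taking expectations,
\begin{equation}\label{eq:flow}
CL_k^2L^{d-2}\sum_i\Ea\big[a_i^t|\delta_{i1}+D_if|\big]\geq c\,\frac{L_k}L\,\big(L_k-8L-2\|f\|_\infty\big).
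\end{equation}
Let $k\to\infty$ and apply Cauchy--Schwarz. This gives $\sigma(t)\geq cL^{2-2d}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:criterion}}]
Let $\varepsilon=(2Mw(t))^{1/2}L^{-(d-2)/2}$. For large $L$ we have $t-\varepsilon\in I$ and $w(t+3\varepsilon)\leq2w(t)$. So \eqref{eq:eps} holds with $t+\varepsilon$ in place of $t$. By Lemma~\ref{lem:shift} and \eqref{eq:criterion},
\[
\Pa[\cO^{t+3\varepsilon}\notin A_0]+\Pa[\cO^{t-\varepsilon}\notin A_0']\leq2\delta+2e^{CM}\sqrt\delta .
\]
The right side does not depend on $L$ or $t$, and it is at most $\delta_0$ for small $\delta$. Proposition~\ref{prop:renorm} gives $\sigma(t+\varepsilon)>0$. The claim follows because $\sigma$ is non-increasing.
\end{proof}

\section{Continuity of the conductivity}\label{sec:sigma}

In this section we show that positive conductivity forces a single cluster to dominate in a large box, and we deduce Theorem~\ref{thm:sigma}. We write $\nabla_i^*F(x)=F(x)-F(x-e_i)$.

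\begin{lemma}\label{lem:current}
Suppose that $\sigma(t)>0$. Then $\theta(t)>0$. Moreover, there are stationary square-integrable fields $J_i^j(x)$, $1\leq i,j\leq d$, such that
\[
\sum_i\nabla_i^*J_i^j=0,\qquad \Ea[J_i^j(0)]=\delta_{ij},
\]
and such that $J_i^j(x)=0$ unless $\{x,x+e_i\}$ is an edge of the infinite cluster of $\cO^t$.
\end{lemma}

\begin{proof}
Work in the Hilbert space of square-integrable random vectors $(a_i^tV_i)_{i\leq d}$. Let $\mathcal D$ be the closure of the set of vectors $(a_i^tD_if)_i$ with $f$ bounded. Let $V^j$ be the projection of $(a_i^t\delta_{ij})_i$ on $\mathcal D^\perp$. The quadratic form $\xi\mapsto\|\sum_j\xi_jV^j\|^2$ is invariant under signed permutations of the coordinates, and it equals $\sigma(t)$ at $e_1$. Hence $\Ea[V_i^j]=\langle V^i,V^j\rangle=\sigma(t)\delta_{ij}$. Put $J_i^j(x)=\sigma(t)^{-1}V_i^j\circ\tau_x$. Orthogonality to $\mathcal D$ says exactly that $J^j$ is divergence-free.

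Let $\chi_n$ be the indicator that $0$ lies in a cluster with at most $n$ vertices. Multiplication by $\chi_n$ is self-adjoint and preserves $\mathcal D$, so it commutes with the projection. Also $(\chi_na_i^t\delta_{ij})_i\in\mathcal D$: take for $f$ the product of $-\chi_n$ and the $j$th coordinate of the barycenter of the cluster of $0$. Thus $\chi_nV^j=0$ for all $n$, and $J$ vanishes on finite clusters. As $J\neq0$, we get $\theta(t)>0$.
\end{proof}

We use the following form of Ne\v{c}as' inequality \cite{Ne}, see also \cite[Chapter IV]{BF}. Let $Q\subseteq\R^d$ be an open cube, and let $\rho\in L^2(Q)$ have mean $\rho_Q$. Suppose that $\partial_j\rho=\operatorname{div}G^j$ in the sense of distributions for each $j$, with $G^j\in L^2(Q;\R^d)$. Then
\begin{equation}\label{eq:necas}
\|\rho-\rho_Q\|_{L^2(Q)}\leq C(d)\sum_j\|G^j\|_{L^2(Q)} .
\end{equation}
By scaling, the constant does not depend on the size of $Q$.

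\begin{proposition}\label{prop:lln}
If $\sigma(t)>0$, then $K_L^t/|B_L|\to\theta(t)$ in $\Pa$-probability.
\end{proposition}

\begin{proof}
Let $\theta_r$ be the probability that the cluster of $0$ reaches distance $r$, so that $\theta_r\downarrow\theta(t)$. By the ergodic theorem, $\limsup K_L^t/|B_L|\leq\theta_r$ for each $r$. It remains to prove the lower bound.

Let $\cS$ be the infinite cluster, which is unique by Lemma~\ref{lem:unique}. Fix integers $2\leq r\leq r'$. For a field $F$, let $\overline F(x)$ be its average over $B(x,r)$. Call $x$ \emph{typical} if $\cS\cap B(x,r)$ is non-empty and contained in one cluster of $B(x,r')$. Writing $\|\cdot\|$ for the Euclidean norm of a matrix, put
\[
W(x)=\|\overline J(x)-\mathrm{Id}\|+\one\{x\text{ is not typical}\}\,\overline{\|J\|}(x).
\]
Let $\eta>0$ be small. As $r'\to\infty$, the event that $0$ is not typical decreases to $\{\cS\cap B_r=\varnothing\}$, and on that event $\overline{\|J\|}(0)=0$. By the mean ergodic theorem, we can therefore choose $r$ and then $r'$ so that
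\[
\Ea[W(0)^2]+\Pa[0\text{ is not typical}]\leq\eta .
\]
Let $B'=B_{L-2r'}$. With high probability as $L\to\infty$,
\begin{equation}\label{eq:typical}
\sum_{x\in B_L}\big(W(x)^2+\one\{x\text{ is not typical}\}\big)\leq2\eta|B'| .
\end{equation}
We work on this event.

Let $Y$ be any union of clusters of $B_L$. Put $\rho(x)=1$ if $x$ is typical and $\cS\cap B(x,r)\subseteq Y$, and $\rho(x)=0$ otherwise. No open edge of $B_L$ joins $Y$ to its complement. So $\one_YJ^j$ is divergence-free in $B_{L-1}$, and its local average is divergence-free in $B_{L-r-1}$. At a typical point of $B_{L-r'}$ we have $\overline{\one_YJ}=\rho\overline J$. Hence $F=\overline{\one_YJ}-\rho\,\mathrm{Id}$ satisfies
\begin{equation}\label{eq:div}
\|F\|\leq W\ \text{ in }B_{L-r'},\qquad \nabla_j^*\rho=-\sum_i\nabla_i^*F_i^j\ \text{ in }B_{L-r'-1}.
\end{equation}

Extend lattice functions to $\R^d$ so that they are constant on the cubes $x+[0,1)^d$. Put $M_iu(x)=\int_0^1u(x-se_i)\,ds$, so that $\partial_iM_iu=\nabla_i^*u$. Then \eqref{eq:div} becomes
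\[
\partial_j\rho=\partial_j(\rho-M_j\rho)-\sum_i\partial_iM_iF_i^j,\qquad\text{with}\qquad|\rho-M_j\rho|\leq|\nabla_j^*\rho|\leq\sum_i|\nabla_i^*F_i^j| .
\]
Let $m(Y)$ be the average of $\rho$ over $B'$. Since $\rho$ takes the values $0$ and $1$, inequalities \eqref{eq:necas} and \eqref{eq:typical} give
\[
m(Y)\big(1-m(Y)\big)\leq C\eta .
\]
This holds for all $Y$ at once, because $W$ does not depend on $Y$.

The function $m$ is additive over clusters. By \eqref{eq:typical}, the union of all clusters has $m\geq1-2\eta$. Add the clusters one at a time. As $m$ avoids the interval $(2C\eta,1-2C\eta)$, a single cluster must have $m\geq1-4C\eta$. This cluster contains all but $4C\eta|B'|$ points of $\cS\cap B'$. Since $\cS$ has density $\theta(t)$ and $\eta$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:sigma}, Part I}]
We prove everything except the last sentence of the theorem. Lemma~\ref{lem:current} and Proposition~\ref{prop:lln} show that (i) implies (ii). By monotonicity, (iii) implies (i).

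Assume (ii), and write $\theta=\theta(t)$. Let $\eta=9^{-d}\theta/100$, and fix $r$ with $\theta_r\leq\theta+\eta$. Mark a vertex if its cluster reaches distance $r$ from it, and take $m=\frac23\theta L^d$. With high probability as $L\to\infty$, the following statements hold.
\begin{itemize}
\item Each $Q_y$ with $|y|\leq L$ has between $0.9\,\theta L^d$ and $1.1\,\theta L^d$ marked vertices.
\item The box $B_{4L}$ has at most $(\theta+2\eta)|B_{4L}|$ marked vertices.
\item Its largest cluster has at least $(\theta-\eta)|B_{4L}|$ vertices, all of which are marked.
\end{itemize}
The largest cluster then misses at most $0.03\,\theta L^d$ marked vertices, so $A_0\cap A_0'$ occurs. Theorem~\ref{thm:criterion} gives (iii).

Next we show that $\sigma$ does not vanish identically on $I$. Mark all open vertices, and take $m=\frac23\Q[0\in\Ci]L^d$. Then $A_0'$ holds with high probability, uniformly in the level. By the standard coarse-graining of supercritical percolation \cite{AP}, with high probability any two points of $\Ci\cap B_{2L}$ are joined by a path in $\Ci$ which stays within distance $\sqrt L$ of the segment between them. For the GFF, take $\varepsilon=1$, fix a large $L$ and let $t\to-\infty$. Then \eqref{eq:eps} and \eqref{eq:seed} hold.

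For interlacements, take $\varepsilon=5ML^{2-d}$ and $t=3\varepsilon$, so that \eqref{eq:eps} holds. The $\sqrt L$-neighborhood of such a segment has capacity $o(L^{d-2})$ in $\Z^d$, and hence in $\Ci$. So each of the above paths is vacant at level $5\varepsilon$ with probability $1-o(1)$. The expected number of pairs in $\Ci\cap B_{2L}$ that are not connected in $\cO^{5\varepsilon}\cap B_{4L}$ is therefore $o(L^{2d})$. With high probability, one cluster of $B_{4L}$ contains all but $o(L^d)$ points of $\Ci\cap B_{2L}$. Thus \eqref{eq:seed} holds for large $L$. In both models, Proposition~\ref{prop:renorm} gives a level with $\sigma>0$.

Let $\bar t=\sup\{t:\sigma(t)>0\}$. Lemma~\ref{lem:current} gives $\bar t\leq t_*$, so $\bar t\in I$. Since (i) implies (iii), $\sigma(\bar t)=0$. For each bounded $f$, the sum in \eqref{eq:sigma} is continuous in $t$, because $\Phi_0$ has no atom in $I$. So $\sigma$ is upper semicontinuous. Being non-negative, it is continuous at each of its zeros. This proves continuity at $\bar t$ and \eqref{eq:main}.
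\end{proof}

\section{Absence of a giant cluster at the critical level}\label{sec:giant}

In this section $p=1$. Both models are then translation invariant and positively associated, see \cite{Pitt,Te09}. In particular, if a union of $n$ increasing events has probability at least $1-\eta$, then one of them has probability at least $1-\eta^{1/n}$. This is the square-root trick.

Fix $t\in I$ and assume that
\begin{equation}\label{eq:assume}
\Pa[K_L^t\geq2\beta|B_L|]\to1\quad\text{as $L\to\infty$ along a set }\mathcal N\subseteq\mathbb N,
\end{equation}
for some $\beta>0$. We show that \eqref{eq:criterion} then holds at arbitrarily large scales. Constants may now depend on $t$ and $\beta$ as well.

The first step is a pointwise connection bound. A similar fact for finite transitive graphs goes back to Schramm, see \cite{EH}.

\begin{lemma}\label{lem:twopoint}
There are $c_1,C_1>0$ such that, for all large $L\in\mathcal N$ and all $v\in B_L$, the points $0$ and $v$ lie in the same cluster of $B_{C_1L}$ with probability at least $c_1$.
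\end{lemma}

\begin{proof}
Let $q(v)$ be the probability that $0$ and $v$ lie in the same cluster of $B_{2L}$. By \eqref{eq:assume} and translation invariance, $\sum_{v\in B_{2L}}q(v)\geq\beta^2|B_L|$. So for some $c>0$, the set $V=\{v\in B_{2L}:q(v)\geq c\}$ has at least $cL^d$ elements.

Choose a maximal family $z_1,\dots,z_n\in B_L$ such that the sets $z_i+V$ are disjoint. Then $n\leq C$, and the sets $z_i+V-V$ cover $B_L$. Follow a lattice path in $B_L$ from $0$ to $v$, and each time it enters one of these sets, skip to its last vertex in that set. This writes $v$ as a sum of at most $4n$ elements of $V\cup(-V)$ and at most $n$ unit vectors. The claim follows by positive association.
\end{proof}

For $K\in\mathbb N$, call a cluster of $B_{4KL}$ \emph{$K$-dense} if it has at least $\beta|B_L|$ vertices in $B(z,L)$ for every $z\in B_{KL}$.

\begin{lemma}\label{lem:dense}
For each $K\in\mathbb N$, a $K$-dense cluster exists with high probability along $\mathcal N$.
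\end{lemma}

\begin{proof}
For a lattice rectangle $P$, let $\mathcal G(P)$ be the event that some connected open subset of $P+B_L$ has at least $\beta|B_L|$ vertices in $B(z,L)$ for every $z\in P$. This event is increasing. By \eqref{eq:assume}, it has high probability for $P=[0,\beta L/d]^d\cap\Z^d$.

Suppose that $\mathcal G(P)$ has high probability for rectangles $P=P(L)$ whose sides $s_1,\dots,s_d$ are at least $cL$. Fix a direction $i$. Put $n=\lfloor1/\beta\rfloor+1$ and $h=\lfloor s_i/n\rfloor$. The rectangles $P_j=P+jhe_i$, $0\leq j<n$, have a common point $z$. With high probability all the events $\mathcal G(P_j)$ occur. Since $n\beta>1$, two of the sets realizing them intersect in $B(z,L)$. Then $\mathcal G(P_j\cup P_{j'})$ occurs for some $j<j'$.

By the square-root trick, there is a deterministic pair $(j,j')$, which may depend on $L$, for which this event has high probability. The set $P_j\cup P_{j'}$ is a rectangle. Its $i$th side lies in $[s_i+h,2s_i]$, and its other sides are unchanged.

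After a number of such steps that is bounded uniformly in $L$, all sides lie in $[2KL,4KL]$. A translate of this rectangle contains $B_{KL}$ and is contained in $B_{3KL}$.
\end{proof}

Next we show that a dense cluster absorbs every other giant. As in the uniqueness proof of Aizenman, Kesten and Newman \cite{AKN}, we bound the effect of merging two clusters by the fluctuations of a spatial average. Here the merging takes place at scale $L$, instead of at a single edge.

\begin{lemma}\label{lem:absorb}
For $\eta>0$, let $\mathcal B$ be the event that $B_{4KL}$ has a $K$-dense cluster and also another cluster with at least $\eta|B_{KL}|$ vertices in $B_{KL}$. Then
\[
\lim_{K\to\infty}\ \limsup_{L\to\infty,\ L\in\mathcal N}\Pa[\mathcal B]=0 .
\]
\end{lemma}

\begin{proof}
Let $K\geq C_1$ and $\Lambda=B_{4KL}$. Put $Y=|\Lambda|^{-2}\sum_{\mathcal K}|\mathcal K|^2\in[0,1]$, where $\mathcal K$ runs over the clusters of $\Lambda$. For $x\in B_{KL}$ and $v\in B_L$, let $Y^{x,v}$ be the same quantity computed after adding an edge between $x$ and $x+v$ if both are open. It is an increasing function of $\cO^t$, and $Y^{x,v}\geq Y$.

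Let $E_{x,v}$ be the increasing event that $x$ and $x+v$ lie in the same cluster of $B(x,C_1L)$. Its probability does not depend on $x$, and it is at least $c_1$ by Lemma~\ref{lem:twopoint}. On $E_{x,v}$ we have $Y^{x,v}=Y$. Positive association gives
\[
\Ea[Y^{x,v}]\leq\Ea[Y^{x,v}\,|\,E_{x,v}]=\Ea[Y]+\frac{\Cov(Y,\one_{E_{x,v}})}{\Pa[E_{0,v}]} .
\]
We average over $x$ and use Cauchy--Schwarz and Corollary~\ref{cor:lln}. For each $v\in B_L$, this yields
\begin{equation}\label{eq:merge}
\frac1{|B_{KL}|}\sum_{x\in B_{KL}}\Ea[Y^{x,v}-Y]\leq c_1^{-1}\gamma(K/C_1)^{1/2}.
\end{equation}

On $\mathcal B$, let $\mathcal K$ be the dense cluster and $\mathcal K'$ the other one. A proportion at least $\eta$ of the points $x\in B_{KL}$ lie in $\mathcal K'$. For each of them, $x+v\in\mathcal K$ for a proportion at least $\beta$ of the $v\in B_L$. For all these pairs, $Y^{x,v}-Y=2|\mathcal K||\mathcal K'|/|\Lambda|^2\geq c\eta$. Averaging \eqref{eq:merge} over $v$, we get $\Pa[\mathcal B]\leq C\eta^{-2}\gamma(K/C_1)^{1/2}$.
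\end{proof}

\begin{proposition}\label{prop:giant}
Assumption \eqref{eq:assume} implies that $t<\bar t$.
\end{proposition}

\begin{proof}
Put $\ell=4KL$. Apply Lemma~\ref{lem:dense} with $K$ and with $12K$, and Lemma~\ref{lem:absorb} with $12K$. Let $K$ tend to infinity slowly enough with $L\in\mathcal N$. We obtain a constant $\eta>0$ and a sequence of scales $\ell\to\infty$ along which the following two events have high probability:
\begin{enumerate}
\item[(E)] some cluster of $B_\ell$ has at least $\eta\ell^d$ vertices;
\item[(U)] all connected open subsets of $B_{3\ell}$ with at least $\eta\ell^d$ vertices lie in a single cluster of $B_{12\ell}$.
\end{enumerate}

Mark $y$ if it lies in a cluster of $B(y,2\ell)$ with at least $\eta\ell^d$ vertices. All vertices of a cluster as in (E) are marked. So the probability $\varrho$ that $0$ is marked is at least $c\eta$. Let $K'\geq12$ be an integer, put $L'=K'\ell$, and consider the test at scale $L'$ with this marking and $m=\frac23\varrho(L')^d$.

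By Corollary~\ref{cor:lln} and Chebyshev's inequality, we can fix $K'$, independently of $\ell$, so that the following has probability at least $1-\delta/2$: each of the $3^d$ cubes $Q_y$ with $|y|\leq L'$ contains more than $m$ and at most $2m$ marked vertices.

With high probability, the translates of (E) and (U) occur at all points of $\ell\Z^d\cap B_{3L'}$, since the number of these points is bounded. Then (U) connects the clusters provided by (E) at neighboring points. It also connects each marked vertex of $B_{2L'}$ to the cluster provided by (E) at a nearest point. So all marked vertices of $B_{2L'}$ lie in one cluster of $B_{4L'}$. Hence \eqref{eq:criterion} holds at scale $L'$ for all large $\ell$ in our sequence. Theorem~\ref{thm:criterion} gives $t<\bar t$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:giant} and of Theorem~\ref{thm:sigma}, Part II}]
If \eqref{eq:nogiant} failed, Proposition~\ref{prop:giant} would give $t_*<\bar t$. This contradicts $\bar t\leq t_*$.

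Now let $t<s<t_*$. The sharpness theorems \cite{DGRS,DGRST} state that, with probability at least $1-Ce^{-R^c}$, the set $\cO^s\cap B_R$ has a cluster of diameter at least $R/5$, and any two of its clusters of diameter at least $R/10$ are connected in $\cO^t\cap B_{2R}$. Here $c$ and $C$ depend on $s$ and $t$. Apply this around every point of $B_{L/2}$, with $R=\lfloor\sqrt L\rfloor$ and with $2R$. With high probability, all points of $B_{L/2}$ in the infinite cluster of $\cO^s$ then lie in one cluster of $\cO^t\cap B_L$. As $\theta(s)>0$, assumption \eqref{eq:assume} holds at level $t$. Proposition~\ref{prop:giant} gives $t<\bar t$. Hence $\bar t=t_*$, and the last sentence of Theorem~\ref{thm:giant} follows as well.
\end{proof}

We close with some consequences and with the questions that remain.

\begin{remark}\label{rem:final}
\begin{enumerate}
\item Let $F_L$ be the maximal number of edge-disjoint open left-to-right crossings of $[0,L]^d$. The summation used for \eqref{eq:flow} gives $\limsup_LL^{1-d}\Ea[F_L]\leq(d\sigma(t))^{1/2}$. So the flow constant also vanishes continuously at $t_*$, which extends the theorem of \cite{Zhang} to both models. By the variational formula for the diffusion matrix \cite{DFGW}, the random walk on $\cO^{t_*}$ has zero diffusivity, whether or not its cluster is infinite.

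\item Let $\xi(t)$ be the smallest scale $L\geq L_*(t)$ at which some test satisfies \eqref{eq:criterion}. Theorem~\ref{thm:criterion} gives $\xi(t)\geq c(\bar t-t)^{-2/(d-2)}$ as $t\uparrow\bar t$. The exponent $2/(d-2)$ is the value predicted for the correlation length exponent in dimensions $3\leq d\leq6$, see \cite{We}.

\item We have not proved that $\theta(t_*)=0$, nor that $K_L^{t_*}/|B_L|\to0$. By Theorem~\ref{thm:sigma}, the equality $\theta(t_*)=0$ is equivalent to the law of large numbers $K_L^{t_*}/|B_L|\to\theta(t_*)$. On $\Z^d$, Theorem~\ref{thm:giant} shows that a critical infinite cluster would have to break into many pieces at all large scales. Precisely, for each $n$, the probability that at least $n$ clusters of $B_{2L}$ join $B_L$ to the boundary of $B_{2L}$ would stay bounded away from $0$. For independent percolation, this scenario is excluded by the inequality of \cite{KN}. We know of no substitute for that inequality here. We have also not addressed whether $\bar t=t_*$ when $p<1$.
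\end{enumerate}
\end{remark}

\end{document}
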